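# The vanishing diffusion–dispersion limit for the cubic conservation law

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for initial data of bounded variation and arbitrary size, the solutions of the modified KdV–Burgers equation converge to a unique limit as diffusion and dispersion vanish in balance. We treat the sign of dispersion that produces undercompressive shocks. The limit satisfies the kinetic relation predicted by travelling waves. We also prove a contraction estimate for undercompressive shocks of any amplitude under arbitrarily large perturbations.

## 1. The problem and the results

Fix $b>0$ and consider, for $0<\varepsilon\le1$,

$$u_t+(u^3)_x=3b\varepsilon\,u_{xx}+2\varepsilon^2u_{xxx}.\tag{1}$$

This is $u_t+(u^3)_x=\nu u_{xx}+\alpha\nu^2u_{xxx}$ with $\nu=3b\varepsilon$ and an arbitrary ratio $\alpha=2/(9b^2)>0$. It is the standard model for nonclassical shocks [16]. The problem is to show that the solutions converge as $\varepsilon\to0$, and to identify the limit.

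### Previous results

Jacobs, McKinney and Shearer [12] classified the travelling waves. Up to endpoint cases, the pairs $(u_l,u_r)$ that they join form the following set $\mathcal J$. It consists of the pairs with $u_l>0$ and

$$\max(-u_l/2,\,-b)\le u_r<u_l,\qquad\text{or}\qquad u_l>2b,\quad u_r=b-u_l,\tag{2}$$

together with their negatives. The second alternative is the *kinetic relation*. These shocks are undercompressive and violate Oleinik's condition.

Schonbek [19] and Hayes and LeFloch [10] proved that a *subsequence* of solutions converges to *some* weak solution. Kondo and LeFloch [14] proved the analogous result for Lipschitz fluxes. They conjectured that the whole sequence converges in the balanced regime, and noted that this requires a uniqueness theorem for nonclassical solutions. Nonclassical solutions have been constructed by front tracking [1, 15]. Their uniqueness is known under a tame variation condition, assuming that a Lipschitz semigroup exists [2]. These results do not show that limits of (1) obey (2).

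The undercompressive profiles were known to be stable under small perturbations when diffusion is weak relative to dispersion (Dodd [7], using Howard and Zumbrun [11]). Kang and Vasseur's method of contraction with shifts [13] has recently been applied to KdV–Burgers shocks [4] and to the cubic flux with the opposite sign of dispersion [8, 9]. Those works concern classical waves.

To my knowledge, convergence of the whole family and validity of the kinetic relation in the limit were open for (1), even for general Riemann data.

### New results

Fix a smooth function $\bar u$ with $\bar u'$ compactly supported. Let $u^\varepsilon$ solve (1) with data $u_0^\varepsilon\in\bar u+H^1(\mathbb R)$ such that

$$\sup_\varepsilon\big(\|u_0^\varepsilon-\bar u\|_{2}+\|u_0^\varepsilon-\bar u\|_{4}+\varepsilon\|\partial_xu_0^\varepsilon\|_2\big)<\infty,\qquad u_0^\varepsilon\to u_0\ \text{ in }\mathcal D'.\tag{3}$$

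For example, one may mollify any $u_0\in\bar u+L^2\cap L^4$ at scale $\varepsilon$.

For a continuous function $\Phi(t,x)$, let $D^+\Phi(z)$ be the set of gradients $(\tau,k)=(\varphi_t,\varphi_x)(z)$ of $C^1$ functions $\varphi$ such that $\Phi-\varphi$ has a local maximum at $z$. Define $D^-\Phi(z)$ in the same way with minima.

**Definition.** A function $u\in L^6_{loc}([0,\infty)\times\mathbb R)$ is an *admissible solution* with data $u_0$ if it has a potential $\Phi$, uniformly continuous on each strip $[0,T]\times\mathbb R$, with

$$\Phi_x=u,\qquad\Phi_t=-u^3,\qquad\Phi(0,x)=\int_0^xu_0,$$

and the following conditions hold for $t>0$:

- **(E)** $(u^2/2)_t+(3u^4/4)_x\le0$ in distributions.
- **(A+)** $(k+b)(\tau+k^3)\le0$ for all $(\tau,k)\in D^+\Phi$.
- **(A−)** $(k-b)(\tau+k^3)\le0$ for all $(\tau,k)\in D^-\Phi$.

For $|k|<b$, conditions (A±) are the usual viscosity inequalities for $\Phi_t+\Phi_x^3=0$. For $|k|>b$, one of the two is reversed. The definition, like (1), is invariant under $u\mapsto-u$.

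**Theorem A.** Assume (3). Every sequence $\varepsilon\to0$ has a subsequence along which $u^\varepsilon$ converges in $L^p_{loc}([0,\infty)\times\mathbb R)$, for all $p<6$, to an admissible solution with data $u_0$.

For uniqueness we use the following hypothesis.

**(H)** $u_0\in L^\infty$, and there are $0<\beta'<\beta<b$ such that $u_0-k$ changes sign finitely many times for each $k\in\{\pm\beta,\pm\beta'\}$.

The sign condition means that $\int_0^x(u_0-k)$ is monotone on each of finitely many intervals covering $\mathbb R$. By the coarea formula, every $u_0\in BV(\mathbb R)$ satisfies (H).

**Theorem B (main theorem).** Assume (3) and (H).

1. There is exactly one admissible solution $u$ with data $u_0$. The whole family $u^\varepsilon$ converges to it in $L^p_{loc}$ for all $p<6$.
2. We have $\|u\|_\infty\le\|u_0\|_\infty$. At every approximate jump point of $u$, the pair $(u_l,u_r)$ lies in $\mathcal J$.
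3. Every bounded weak solution in $BV_{loc}((0,\infty)\times\mathbb R)$ with data $u_0$, whose jumps lie in $\mathcal J$ up to an $\mathcal H^1$-null set, equals $u$.

Let $U(x/t)$ be the nonclassical Riemann solution of [12] with data $u_L,u_R$. For $u_L\ge0$ it consists of:

- a rarefaction, if $u_R\ge u_L$;
- a shock, if $\max(-u_L/2,-b)\le u_R<u_L$;
- a shock to $-u_L/2$ and an attached rarefaction, if $u_L\le2b$ and $u_R<-u_L/2$;
- an undercompressive shock to $b-u_L$ and a classical wave from $b-u_L$ to $u_R$, if $u_L>2b$ and $u_R<-b$.

The case $u_L<0$ follows by symmetry.

**Corollary.** For all Riemann data, $u^\varepsilon\to U(x/t)$. Moreover, fix $\varepsilon=1$ and let $u$ solve (1) with any data in $\bar u+H^1$, where $\bar u(-\infty)=u_L$ and $\bar u(+\infty)=u_R$. Then $u(t,t\,\cdot)\to U$ in $L^2_{loc}(\mathbb R)$ as $t\to\infty$.

The last result is uniform in time.

**Theorem C.** Let $a>0$, $u_l=b/2+a$ and $u_r=b/2-a$. (The values $a>3b/2$ give all the undercompressive shocks in (2).) Let $u$ solve (1) with any data in $\bar u+H^1$, where $\bar u$ has end states $u_l,u_r$. Put

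$$E(t,X)=\int_{-\infty}^X(u-u_l)^2dx+\int_X^\infty(u-u_r)^2dx,$$

$$\mathcal F(t)=-4a\varepsilon\log\Big(\frac a\varepsilon\int_{\mathbb R} e^{-E(t,X)/(4a\varepsilon)}dX\Big).$$

Then $\mathcal F$ is nonincreasing, and for all $t\geq0$,

$$\min_XE(t,X)\le4\min_XE(0,X)+23a\varepsilon .$$

Uniqueness for general $L^\infty$ data, other fluxes and the opposite sign of dispersion are not settled here.

### The idea

The starting point is contraction with shifts, as used for the cubic flux by Eun, Han and Kim [9]. There one measures the relative entropy to a shock at a well-chosen position $X(t)$. The estimate is closed by a Poincaré-type inequality in a variable $y\in(0,1)$.

We instead average over *all* shifts, with the Gibbs weight $e^{-E/(4a\varepsilon)}$. This weight is an exponential of the potential $\Phi$, and it satisfies an exact balance law. The balance law persists when the shock is replaced by an arbitrary test function, and this gives (A±).

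Such exponentials are familiar from the Cole–Hopf and Miura transformations. The latter was used for mKdV kinks by Merle and Vega [18].

Throughout, we write

$$\Phi_k=\Phi-kx+k^3t .$$

## 2. The balance law and the proof of Theorem C

The linear part of (1) has the same $L^2$ smoothing as the heat equation. The usual fixed point argument therefore gives a local solution in $\bar u+C_tH^1$, with $u-\bar u\in H^\infty$ for $t>0$. Estimate (8) below makes it global.

Put $\nu=3b\varepsilon$, $P=u^3-2\varepsilon^2u_{xx}$ and $F=P-\nu u_x$, so that $u_t+F_x=0$. Define the potential by $\Phi_x=u$, $\Phi_t=-F$ and $\Phi(0,0)=0$. Multiplying (1) by $u$ and by $P$ gives

$$(u^2/2)_t+(Q_1)_x=-\nu u_x^2,\tag{4}$$

$$(u^4/4+\varepsilon^2u_x^2)_t+(Q_2)_x=-3\nu u^2u_x^2-2\nu\varepsilon^2u_{xx}^2,\tag{5}$$

where

$$Q_1=\tfrac34u^4-\nu uu_x-2\varepsilon^2uu_{xx}+\varepsilon^2u_x^2,\qquad Q_2=\tfrac12P^2-\nu u^3u_x-2\varepsilon^2u_xu_t.$$

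**Lemma 1.** Let $\varphi(t,x)$ be smooth. Put

$$k=\varphi_x,\qquad v=u-k,\qquad\rho=e^{(\Phi-\varphi)/\varepsilon},\qquad G=3k^2+v^2-3bv-2\varepsilon v_x .$$

Then

$$\varepsilon\rho_t+\varepsilon(\rho G)_x=-\rho\big[\varphi_t+k^3+3(k+b)v^2-\varepsilon(6k+3b)k_x-2\varepsilon^2k_{xx}\big].\tag{6}$$

*Proof.* We have $\varepsilon\rho_x=v\rho$. Hence

$$\varepsilon\rho_t/\rho=-(v+k)^3+3b\varepsilon(v+k)_x+2\varepsilon^2(v+k)_{xx}-\varphi_t,$$

$$\varepsilon(\rho G)_x/\rho=3k^2v+v^3-3bv^2+6\varepsilon kk_x-3b\varepsilon v_x-2\varepsilon^2v_{xx}.$$

Add the two lines. ∎

**Proof of Theorem C.** Let $m=b/2$ and $v=u-m$. Since $\partial_XE=-4av$, the quantity $c(t)=E(t,X)+4a\Phi_m(t,X)$ does not depend on $X$. Differentiate it using (1) and (4), and let $X\to-\infty$. This gives

$$c'=6\int_{u_r}^{u_l}(s-u_r)s^2ds+4a(m^3-u_l^3)-6b\varepsilon\|u_x\|_2^2=-2ba^3-6b\varepsilon\|u_x\|_2^2 .$$

The function $\rho=e^{\Phi_m/\varepsilon}$ decays exponentially in $x$, and $\mathcal F=c-4a\varepsilon\log(\frac a\varepsilon\int\rho)$. Let $p=\rho/\int\rho$ and $K=\int v^2p$. Integrating (6) with $\varphi=mx-m^3t$ yields

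$$\mathcal F'=-2ba^3-6b\varepsilon\|v_x\|_2^2+18abK.\tag{7}$$

Set $y(x)=\int_{-\infty}^xp\in(0,1)$. Since $\varepsilon p_x=vp$ and $\int(y-\frac12)^2p\,dx=\frac1{12}$, we have

$$K=-\varepsilon\int v_xp\le\varepsilon\|v_x\|_2\|p\|_2,\qquad\varepsilon\|p\|_2^2=-\int v\,(y-\tfrac12)\,p\le\sqrt{K/12}.$$

With $r=\sqrt{3K}$, these imply $\varepsilon\|v_x\|_2^2\ge\frac23r^3$. Therefore

$$\mathcal F'\le-2b(a^3+2r^3-3ar^2)=-2b(a-r)^2(a+2r)\le0 .$$

Let $E_0=E(t,X_0)$ be the minimum of $E(t,\cdot)$. The step functions located at $X$ and $X_0$ have squared $L^2$ distance $4a^2|X-X_0|$. By the triangle inequality,

$$\tfrac12\big(E_0+a^2|X-X_0|\big)\le E(t,X)\le2E_0+8a^2|X-X_0|.$$

Integration in $X$ gives $\frac12E_0-4a\varepsilon\log16\le\mathcal F\le2E_0$. Since $8\log16<23$, the theorem follows. ∎

## 3. Proof of Theorem A

Fix $T$. Constants are independent of $\varepsilon$. Steps 1 and 3 follow [19, 10], and Step 2 is a Kato-type local smoothing argument.

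**Step 1: energy bounds.** Let $z=u-\bar u$, $\gamma=\bar u^3+\bar u$ and

$$e=\varepsilon^2u_x^2+\tfrac12z^2+\tfrac14z^2(z^2+4\bar uz+6\bar u^2)\ \ge\ \varepsilon^2u_x^2+\tfrac12z^2+\tfrac1{12}z^4 .$$

By (4) and (5),

$$e_t+(Q_1+Q_2-\gamma F)_x=-\nu(1+3u^2)u_x^2-2\nu\varepsilon^2u_{xx}^2-\gamma'F.$$

The flux has limits at $\pm\infty$ that do not depend on $\varepsilon$. Moving derivatives onto the compactly supported function $\gamma'$ gives $|\int\gamma'F|\le C(1+\int e)$. By Gronwall's lemma,

$$\sup_{t\le T}\int e\,dx+\int_0^T\!\!\int\big(\varepsilon(1+u^2)u_x^2+\varepsilon^3u_{xx}^2\big)\le C.\tag{8}$$

**Step 2: an $L^6$ bound.** Let $\vartheta\in C_c^\infty(\mathbb R)$. Multiply the identity for $e$ by $\int_{-\infty}^x\vartheta^2$ and integrate over $[0,T]\times\mathbb R$. By (8),

$$\iint\vartheta^2(Q_1+Q_2-\gamma F)\le C.$$

Also by (8), the terms $Q_1$, $\gamma F$ and $\nu u^3u_x$ are bounded in $L^1_{loc}$. Moreover,

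$$\Big|\varepsilon^2\iint\vartheta^2u_xu_t\Big|=\Big|\varepsilon^2\iint(\vartheta u_{xx}+2\vartheta'u_x)\,\vartheta F\Big|\le C\big(1+\|\vartheta P\|_{L^2_{t,x}}\big).$$

So $\vartheta P$ is bounded in $L^2_{t,x}$. Since $\varepsilon^2u_{xx}\to0$ in $L^2_{t,x}$, the family $u^\varepsilon$ is bounded in $L^6_{loc}$.

**Step 3: compactness.** Let $g_j(u)=\int_0^u(3s^2)^je^{-s^2}ds$. For $j=0,1$,

$$g_j(u)_t+g_{j+1}(u)_x=\big(g_j'(u)(\nu u_x+2\varepsilon^2u_{xx})\big)_x-g_j''(u)\,u_x(\nu u_x+2\varepsilon^2u_{xx}).$$

By (8), the first term on the right tends to zero in $H^{-1}$, and the second is bounded in $L^1$. The $g_j$ are bounded, so Murat's lemma and the div–curl lemma [20] apply. They show that the Young measure $\mu$ of a subsequence satisfies, almost everywhere,

$$\iint\big([g_0][g_2]-[g_1]^2\big)\,d\mu(s)\,d\mu(s')=0,\qquad[g]=g(s)-g(s').$$

By Cauchy–Schwarz the integrand is positive for $s\ne s'$. Thus $\mu$ is a point mass, and the subsequence converges in $L^p_{loc}$ for $p<6$. Passing to the limit in (4) gives (E).

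By (8), $|\Phi^\varepsilon(t,x)-\Phi^\varepsilon(t,y)|\le C(|x-y|+|x-y|^{1/2})$. For each fixed spatial mollifier $\omega$, the function $\partial_t(\Phi^\varepsilon*\omega)=-F*\omega$ is uniformly bounded. So the $\Phi^\varepsilon$ have a common modulus of continuity on $[0,T]\times\mathbb R$. Along a further subsequence, diagonal in $T$, they converge locally uniformly to a potential $\Phi$ as in the definition.

**Step 4: the inequalities (A±).** By symmetry we need only prove (A+). As usual, it suffices to consider a smooth $\varphi$ such that $\Phi-\varphi$ has a strict local maximum, equal to $0$, at a point $z_0$.

Suppose $(\varphi_x+b)(\varphi_t+\varphi_x^3)>0$ at $z_0$, and let $\sigma=\pm1$ be the common sign of the two factors. On a small ball $B$ around $z_0$, and for small $\varepsilon$, the bracket in (6) multiplied by $\sigma$ is at least some $c>0$.

Take $0\le\chi\in C_c^\infty(B)$ with $\chi=1$ near $z_0$. Then (6) gives

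$$c\iint\chi\rho\le\varepsilon\iint\rho\,|\chi_t+G\chi_x|.$$

For some $\delta>0$ we have $\Phi-\varphi\le-3\delta$ on the support of $\nabla\chi$. Since $G$ is bounded in $L^1(B)$, the right side is $O(e^{-2\delta/\varepsilon})$. On the other hand, $\rho\ge e^{-\delta/\varepsilon}$ on a fixed neighbourhood of $z_0$ for small $\varepsilon$. This is a contradiction. ∎

## 4. Admissibility and the kinetic relation

**Proposition 2.** Let $u$ be a bounded weak solution. If $u$ is admissible, all its approximate jumps lie in $\mathcal J$. Conversely, if $u\in BV_{loc}$ and $\mathcal H^1$-almost all its jumps lie in $\mathcal J$, then $u$ is admissible.

*Proof.* The potential $\Phi$ is Lipschitz. At a Lebesgue point of $u$ it is differentiable with gradient $(-u^3,u)$, so (A±) hold there.

At an approximate jump point, the blow-up of $u$ is a single Rankine–Hugoniot discontinuity. By symmetry assume $u_l>u_r$. The blow-up of $\Phi$ is then $\min(u_lx-u_l^3t,\ u_rx-u_r^3t)$. Hence $D^-\Phi$ is empty, and $D^+\Phi$ is the segment joining the two gradients. On this segment,

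$$\tau+k^3=(k-u_l)(k-u_r)(k+u_l+u_r).$$

So (A+) at the point is equivalent to

$$(k+b)(k+u_l+u_r)\ge0\qquad\text{for all }k\in(u_r,u_l).\tag{9}$$

The entropy dissipation of the jump is $\frac14(u_l-u_r)^3(u_l+u_r)$. Thus (E) for the blow-up means $u_l+u_r\ge0$, which forces $u_l>0$.

If $u_r\ge-b$, then (9) says $u_r\ge-u_l/2$. If $u_r<-b$, the first factor in (9) changes sign, and (9) says $u_l+u_r=b$. So (9) and the entropy condition together are equivalent to (2). This proves the first claim.

For the converse, (E) follows from the $BV$ chain rule, since the entropy production is concentrated on the jump set. By the Federer–Vol'pert theorem [3], for almost every $t$ every point $(t,x)$ is either a Lebesgue point or a jump point with states in $\mathcal J$. So (A+) holds on almost every time line.

Suppose $\Phi-\varphi$ has a strict local maximum at $(t_0,x_0)$, with $(\varphi_x+b)(\varphi_t+\varphi_x^3)>0$ there. For small $r$, the Lipschitz function $m(t)=\max_{|x-x_0|\le r}(\Phi-\varphi)(t,x)$ has a local maximum at $t_0$. For almost every $t$ near $t_0$, we have $(\varphi_t+m',\varphi_x)\in D^+\Phi$ at a maximizing $x$. Hence $(\varphi_x+b)m'<0$, and $m$ is strictly monotone near $t_0$. This contradiction proves (A+). Condition (A−) is symmetric. ∎

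## 5. Three lemmas for uniqueness

From now on, "subsolution", "supersolution" and "viscosity solution" refer to the ordinary notions for

$$V_t+V_x^3=0.$$

We use three standard facts [5].

- Sub- and supersolutions are stable under locally uniform limits.
- Each Lipschitz function $g$ generates a Lipschitz viscosity solution $S_tg$, which preserves upper and lower bounds on $g'$.
- Let $\Omega\subset(t_0,t_1)\times\mathbb R$ be bounded and open. Let $V,W\in C(\overline\Omega)$ be a subsolution and a supersolution in $\Omega$. If $V\le W$ on $\partial\Omega\cap\{t<t_1\}$, then $V\le W$ in $\Omega$.

In Lemmas 3 and 4, $u$ is an admissible solution, not assumed bounded. The first adapts an argument of De Lellis, Otto and Westdickenberg [6].

**Lemma 3.**

(a) Let $(\tau,k)\in D^-\Phi(z)$. If $u+k\ge c>0$ almost everywhere near $z$, then $\tau+k^3\ge0$.

(b) Let $(\tau,k)\in D^+\Phi(z)$. If $u+k\le-c<0$ almost everywhere near $z$, then $\tau+k^3\le0$.

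(c) Let $0<\beta<b$. If $u\ge-\beta$ on an open set, or $u\le\beta$ on it, then $\Phi$ is a viscosity solution there.

*Proof.* (a) Suppose $d=-(\tau+k^3)>0$. Choose $\varphi$ with gradient $(\tau,k)$ at $z$ such that $\Phi-\varphi$ has a strict local minimum $0$ at $z$. On a small ball around $z$, put $\psi=(\delta-\Phi+\varphi)_+$. For small $\delta>0$ it has compact support, and the open set $\Omega_\delta=\{\psi>0\}$ shrinks to $z$ as $\delta\to0$.

Let $v=u-k$, $\eta=\frac12v^2$ and $q=\frac34v^4+2kv^3+\frac32k^2v^2$. By (E) and the equation, $\eta_t+q_x\le0$. Since $\psi_t\in L^2$, $\psi_x\in L^6$, $\eta\in L^3_{loc}$ and $q\in L^{3/2}_{loc}$, we may test with $\psi$:

$$\iint_{\Omega_\delta}\big[(u-\varphi_x)q-(u^3+\varphi_t)\eta\big]\le0 .$$

A direct computation gives $vq-(u^3-k^3)\eta=\frac14v^4(u+k)$. So the integrand equals

$$\tfrac14v^4(u+k)+\tfrac d2v^2+o(1)(v^2+v^4),$$

where $o(1)\to0$ uniformly as $\delta\to0$. For small $\delta$ this forces $v=0$ almost everywhere on $\Omega_\delta$. Then $\psi_t=k^3+\varphi_t<0$ on $\Omega_\delta$, which contradicts $\iint\psi_t=0$.

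(b) This follows by symmetry.

(c) Suppose $u\ge-\beta$. All slopes $k$ in $D^\pm\Phi$ satisfy $k\ge-\beta>-b$, so (A+) gives the subsolution inequality. The supersolution inequality follows from (A−) if $k<b$, and from (a) if $k\ge b$. The other case is symmetric. ∎

The next lemma is a Sturm-type property, proved by the path argument used for lap numbers [17]. A *zigzag* of a function of $x$ is a sequence $x_0<\dots<x_n$ along which its increments are nonzero and alternate in sign.

**Lemma 4.** Let $|k|<b$ and $r,T>0$. There is $\theta>0$ with the following property. Suppose $0\le t_0<t_1\le\min(T,t_0+\theta)$ and $(x_i)$ is a zigzag of $\Phi_k(t_1,\cdot)$. Then $\Phi_k(t_0,\cdot)$ has a zigzag $(y_i)$ with the same signs and with $|y_i-x_i|<r$.

*Proof.* Let $W=\Phi_k$ and $0<\lambda<b-|k|$. Then $|(k+p)^3-k^3|\le C|p|$ for $|p|\le\lambda$, with $C=3b^2$. Fix $h\in C^1$ with

$$h=0\ \text{ on }(-\infty,r/4],\qquad0\le h'\le\lambda,\qquad h(3r/4)>0.$$

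Choose $\theta$ so that $C\theta\le r/4$ and $|W(t,x)-W(s,x)|\le h(3r/4)$ for $t,s\le T$ with $|t-s|\le\theta$.

Let $c<W(t_1,\xi)$. Let $O$ be the component of $(t_1,\xi)$ in

$$\{W>c\}\cap\big([t_0,t_1]\times(\xi-r,\xi+r)\big).$$

We claim that $O$ meets the line $t=t_0$.

If not, the vertical segment from any point of $O$ down to that line contains a point where $W\le c$. So $W-c\le h(3r/4)$ on $O$. For small $\eta>0$, the function

$$W-c-h\big(|x-\xi|-C(t_1-t)\big)-\frac{\eta}{t_1-t}$$

has a positive maximum on $\overline O$. At a maximum point we have $W>c$, $|x-\xi|<r$ and $t<t_1$. The point therefore lies in $O$, and so $t>t_0$. Now (A+) gives

$$\frac\eta{(t_1-t)^2}+Ch'+(k\pm h')^3-k^3\le0,$$

which is impossible. This proves the claim. The same argument applies to sublevel sets, using (A−).

Let $2\delta$ be the smallest absolute increment of the zigzag. Join each peak $(t_1,x_i)$ to a point $(t_0,y_i)$ by a path on which $W>W(t_1,x_i)-\delta$. Join each trough to such a point by a path on which $W<W(t_1,x_i)+\delta$. By the claim, we can keep $|y_i-x_i|<r$. Consecutive paths are disjoint and cross the strip, so $y_i<y_{i+1}$. The increments keep their signs. ∎

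We use three consequences, writing $u(t)=\Phi_x(t,\cdot)$.

- A bound $u(t_0)\ge k$ or $u(t_0)\le k$ on an interval persists for a short time on a slightly smaller interval.
- So does the absence of a *valley* of $\Phi_k$, meaning a three-point zigzag that goes down and then up.
- If $u_0-k$ changes sign finitely many times, so does $u(t)-k$ for every $t$. Indeed, a continuous function has finitely many intervals of monotonicity exactly when its zigzags have bounded length.

**Lemma 5.** Let $I$ be an interval and $r>0$. Let $V$ be uniformly continuous on $[t_0,t_0+\theta]\times I$ and a viscosity solution in the interior. Suppose $V(t_0,\cdot)=g$ on $I$, with $g$ Lipschitz on $\mathbb R$. Then, for $t-t_0$ small enough, $V=S_{t-t_0}g$ at all points at distance at least $r$ from $\mathbb R\setminus I$.

*Proof.* Take $h$ as above with $\lambda=1$, and let $C=3(\operatorname{Lip}g+1)^2$. The functions

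$$S_{t-t_0}g\pm h\big(|x-\xi|-C(t_1-t)\big)$$

are a supersolution and a subsolution. If $t_1-t_0$ is small, uniformly in $\xi$, they enclose $V$ on the bottom and sides of $[t_0,t_1]\times[\xi-r,\xi+r]$. Apply comparison and evaluate at $x=\xi$. ∎

## 6. Uniqueness

**Proposition 6.** If $u_0$ satisfies (H), there is at most one admissible solution with data $u_0$. It satisfies $|u|\le M:=\|u_0\|_\infty$.

The main point is that, near a decreasing interface, the running maximum of $\Phi_{-b}$ yields an ordinary viscosity solution. That solution determines the interface and the boundary values for what lies to its right.

*Proof.* Let $\Phi,\tilde\Phi$ be the potentials of two admissible solutions. Suppose that at time $t_0\ge0$ they coincide and are $M$-Lipschitz in $x$. By continuity, it suffices to prove the same on some interval $[t_0,t_1]$ with $t_1>t_0$. We decrease $t_1$ finitely many times without comment.

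**Step 1: reduction to one interface.** By Lemma 4, there is a finite set $Z$ such that $u(t_0)-k$ has one sign on each component of $\mathbb R\setminus Z$, for each $k\in\{\pm\beta,\pm\beta'\}$. Choose $r>0$ so that the points of $Z$ are more than $8r$ apart.

On each component, either $u(t_0)\ge-\beta$ or $u(t_0)\le\beta$. Lemmas 4, 3(c) and 5 give

$$\Phi=\tilde\Phi=S_{t-t_0}\Phi(t_0)\quad\text{and}\quad|u|\le M\qquad\text{where }\operatorname{dist}(x,Z)\ge r.\tag{10}$$

Consider a point of $Z$, which we translate to $0$. If $u(t_0)\ge-\beta$ on $(-4r,4r)$, or $u(t_0)\le\beta$ there, the same argument covers $[-2r,2r]$. Otherwise, after replacing both solutions by their negatives if necessary,

$$u(t_0)\ge\beta\ \text{ on }(-4r,0),\qquad u(t_0)\le-\beta\ \text{ on }(0,4r).$$

Work in the rectangle $Q=[t_0,t_1]\times[-3r,3r]$. By Lemma 4, both solutions satisfy

$$u\ge\beta\ \text{ for }x\le-r,\qquad\Phi_{-\beta}(t,\cdot)\text{ and }\Phi_{-\beta'}(t,\cdot)\text{ have no valley.}\tag{11}$$

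**Step 2: the envelope.** Define

$$T_kV(t,x)=\max_{-3r\le y\le x}\big[V(t,y)+k(x-y)\big],\qquad\Psi=T_{-b}\Phi .$$

Thus $\Psi_{-b}$ is the running maximum of $\Phi_{-b}$ from the left. Since $-b<-\beta'$,

$$\Phi\le\Psi\le T_{-\beta'}\Phi=T_{-\beta'}\Psi.$$

Introduce the relatively open sets

$$R=\{T_{-\beta'}\Phi>\Phi\},\qquad L=\{(t,x):\Phi_{-\beta}(t,y)>\Phi_{-\beta}(t,x)\text{ for some }y\in(x,3r]\}.$$

The absence of valleys and the definition of $R$ give

$$u\le-\beta'\ \text{ on }R,\qquad u\ge-\beta\ \text{ on }L,\qquad\Psi=\Phi\ \text{ on }L\text{ and on }Q\setminus R.\tag{12}$$

Moreover, $R$ is determined by $\Psi$:

$$R=\{T_{-\beta'}\Psi>\Psi\}.\tag{13}$$

This is clear at points where $\Psi=\Phi$. Where $\Psi>\Phi$, the maximum defining $\Psi$ is attained at some $y<x$. Then $T_{-\beta'}\Phi>\Psi$, and the point belongs to both sets.

**Step 3: $\Psi$ solves the equation almost everywhere.** We first show that $\Psi_{-b}$ is locally constant on $\{\Psi>\Phi\}$ in the interior of $Q$.

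At such a point $(t,x)$, the maximum of $\Phi_{-b}(t,\cdot)$ over $[-3r,x]$ exceeds the value at $x$. By (11), it also exceeds the value at $-3r$. So for $s$ near $t$ and $k$ near $-b$, the maximum

$$m_k(s)=\max_{[-3r,x]}\Phi_k(s,\cdot)$$

is attained in the interior. If $g\in C^1$ and $m_k-g$ has a local maximum at $s$, then (A+) gives $(k+b)g'(s)\le0$. Hence $m_k$ is nonincreasing for $k>-b$ and nondecreasing for $k<-b$. Letting $k\to-b$ shows that $m_{-b}$ is constant. Finally, $\Psi_{-b}(s,y)=m_{-b}(s)$ for $(s,y)$ near $(t,x)$.

It follows that $(\Psi-\Phi-\delta)_+\in W^{1,2}_{loc}$ for each $\delta>0$, with gradient $-\nabla\Phi_{-b}\mathbf 1_{\{\Psi-\Phi>\delta\}}$. Letting $\delta\to0$, we obtain $\Psi\in W^{1,2}_{loc}$ and, almost everywhere,

$$\Psi_t+\Psi_x^3=0,\qquad\Psi_x\ge-b,\qquad\Psi_x=\begin{cases}u&\text{on }\{\Psi=\Phi\},\\-b&\text{on }\{\Psi>\Phi\}.\end{cases}\tag{14}$$

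**Step 4: $\Psi$ is a subsolution.** Let $(\tau,k)\in D^+\Psi(t,x)$. Then $k\ge-b$.

If $k>-b$, then $\Psi=\Phi$ at the point, by Step 3. Since $\Phi\le\Psi$, we have $(\tau,k)\in D^+\Phi$, and (A+) gives $\tau+k^3\le0$.

If $k=-b$, then (14) gives $\Psi_t\le b^3$. So $\tau\le b^3$, which is again $\tau+k^3\le0$.

**Step 5: $\Psi$ is a supersolution.** On $L$ this follows from (12) and Lemma 3(c).

On $R$ we have $-b\le\Psi_x\le0$, and $k\mapsto k^3$ is concave on this range. By (14) and Jensen's inequality, the local mollifications of $\Psi$ are classical supersolutions. Hence $\Psi$ is a supersolution on $R$.

Now let $(t,x)\notin L\cup R$, and suppress $t$. Then $\Psi(x)=\Phi(x)$. Since the point is not in $R$,

$$\Psi(y)\le T_{-\beta'}\Phi(y)\le\Psi(x)-\beta'(y-x)\qquad\text{for }y<x.$$

Since it is not in $L$, we have $\Phi(y)\le\Phi(x)-\beta(y-x)$ for $y>x$. Therefore

$$\Psi(y)\le\Psi(x)-\beta(y-x)\qquad\text{for }y>x.$$

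Any slope $k$ in $D^-\Psi(t,x)$ would satisfy $-\beta'\le k\le-\beta$. This is impossible, so $D^-\Psi(t,x)$ is empty.

**Step 6: the solutions coincide.** We have shown that $\Psi$ and $\tilde\Psi=T_{-b}\tilde\Phi$ are viscosity solutions inside $Q$. They have the same initial value, with slopes in $[-b,M]$. Extend this initial value by constants and apply Lemma 5. We get

$$\Psi=\tilde\Psi\quad\text{and}\quad\Psi_x\le M\qquad\text{for }|x|\le2r.\tag{15}$$

The equality also holds on $[-3r,-r]$, by (10) and (11). By (13), the two solutions therefore have the same set $R$ in $\{x\le2r\}$. Outside $R$, we have $\Phi=\Psi=\tilde\Psi=\tilde\Phi$.

On $\Omega=R\cap\big((t_0,t_1)\times(-2r,2r)\big)$, both potentials are viscosity solutions, by (12) and Lemma 3(c). They agree at $t=t_0$, at $|x|=2r$, and outside $R$. Comparison gives $\Phi=\tilde\Phi$ on $\Omega$.

**Step 7: the bound $|u|\le M$.** By (12), (14) and (15), $u\le M$ for $|x|\le2r$.

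For the lower bound, fix $N>M$ and let $W=\Phi_{-N}$. At the slope $-N$, the subsolution inequality for $\Phi$ holds by Lemma 3(b). The supersolution inequality holds by (A−). Also, $W$ is strictly increasing in $x$ at time $t_0$ and, by (10), for $r\le|x|\le2r$.

Suppose $W(t,x)>W(t,y)$ for some $t<t_1$ and $x<y$ in $[-2r,2r]$. Maximize

$$W(t,x)-W(s,y)-\frac\eta{t_1-t}-\frac\eta{t_1-s}-\frac{(t-s)^2}\delta$$

over $t,s\in[t_0,t_1)$ and $-2r\le x\le y\le2r$. For a small fixed $\eta>0$, the maximum has a positive lower bound independent of $\delta$.

As $\delta\to0$, we have $|t-s|\to0$ at the maximizer. So for small $\delta$, uniform continuity gives $x<y$ and $t,s>t_0$. Strict monotonicity near $\pm2r$ gives $x>-2r$ and $y<2r$. The two viscosity inequalities now read

$$\frac{2(t-s)}\delta+\frac\eta{(t_1-t)^2}\le0\le\frac{2(t-s)}\delta-\frac\eta{(t_1-s)^2},$$

which is a contradiction. Thus $u\ge-N$ for every $N>M$, so $u\ge-M$.

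Applying Steps 2–7 at the finitely many interfaces completes the proof. ∎

## 7. Proofs of Theorem B and the Corollary

Theorem A and Proposition 6 give existence, uniqueness, the bound $\|u\|_\infty\le\|u_0\|_\infty$, and convergence of the whole family. The remaining statements of Theorem B follow from Proposition 2.

The function $U(x/t)$ is a bounded $BV_{loc}$ weak solution with jumps in $\mathcal J$. By Theorem B, it is the limit for Riemann data.

For the long-time statement, put $u^\varepsilon(t,x)=u(t/\varepsilon,x/\varepsilon)$. These functions solve (1), and their data satisfy (3) with $u_0$ the Riemann datum. So $u^\varepsilon\to U(x/t)$ in $L^2_{loc}$. Convergence of the potentials and (8) also give $u^\varepsilon(1,\cdot)\rightharpoonup U$ weakly in $L^2_{loc}$.

Let $0\le\chi\in C_c^\infty(\mathbb R)$. By (4), (8) and an integration by parts, $\frac d{dt}\int\chi(u^\varepsilon)^2\le C$ on $(0,1]$. Hence, for $0<\delta<1$,

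$$\limsup_{\varepsilon\to0}\int\chi\,u^\varepsilon(1,x)^2dx\le\frac1\delta\int_{1-\delta}^1\!\int\chi\,U(x/s)^2\,dx\,ds+C\delta .$$

As $\delta\to0$, the right side tends to $\int\chi U^2$. So the weak convergence is strong. Taking $t=1/\varepsilon$ proves the Corollary. ∎
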